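\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ant}{\operatorname{Ant}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\cone}{\operatorname{Cone}}
\newcommand{\dir}[1]{\overrightarrow{#1}}

\begin{document}

\title{Rank rigidity for CAT(0) manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a group act geometrically on a CAT(0) space which is a topological manifold, or more generally a homology manifold. No regularity of the metric is assumed. We show that the action satisfies the duality condition and that rank rigidity holds: the group contains a rank one isometry, or the space is a symmetric space of higher rank, or the space is a metric product. This settles the conjectures of Ballmann and Buyalo for closed locally CAT(0) manifolds of every dimension. It also identifies the manifolds whose asymptotic cones have no cut-points, and it shows that the group is virtually abelian or contains a nonabelian free group.
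\end{abstract}

\maketitle

\section{Introduction}

The Tits boundary and the asymptotic cones of a CAT(0) space both record how much Euclidean geometry survives at large scales. Kent and Ricks \cite{KR} proved that the cones of a proper cocompact CAT(0) space, with their connecting maps, determine its Tits boundary. They also showed that the cones have cut-points exactly when the Tits diameter is infinite. For a geometric action, that is, a properly discontinuous and cocompact action by isometries, this happens exactly when the group contains a \emph{rank one isometry}, an axial isometry whose axes bound no flat half-plane \cite{BBu}. These results do not say which spaces lie on the other side of the dichotomy.

For Riemannian manifolds the answer is the Rank Rigidity Theorem of Ballmann \cite{Ba85} and Burns--Spatzier \cite{BS}: only products and symmetric spaces of higher rank occur. Ballmann and Buyalo \cite{BBu} conjectured that the same is true of all geodesically complete CAT(0) spaces with a geometric action, once Euclidean buildings are added to the list. The conjecture has been confirmed for two-dimensional polyhedra and three-dimensional Euclidean polyhedra \cite{BB95,BB00}, and for cube complexes \cite{CS}. Without a smooth or combinatorial structure, Ricks \cite{Ricks} obtained rigidity for non-minimal actions on one-dimensional Tits boundaries of diameter $\pi$, and Stadler \cite{St3} proved the conjecture for spaces without $3$-flats. Stadler \cite{St2} also proved it for spaces in which every geodesic lies in an $n$-flat and some periodic $n$-flat bounds no flat half-space.

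We prove the conjecture whenever the underlying space is a manifold. By a \emph{CAT(0) manifold} we mean a proper CAT(0) space which is a homology manifold of positive dimension. The universal cover of any closed topological manifold with a locally CAT(0) metric is an example. Such a metric need not be Riemannian or polyhedral, its geodesics may branch, and the manifold may carry no Riemannian metric of nonpositive curvature \cite{DJ}.

\begin{thmA}[Theorem \ref{rank rigidity}]\label{A}
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item $\Gamma$ contains a rank one isometry.
\item $X$ is an irreducible Riemannian symmetric space of rank at least two.
\item $X$ is a nontrivial metric product.
\end{enumerate}
\end{thmA}

\noindent The Riemannian proofs begin with the fact that the geodesic flow is nonwandering, which is equivalent to the duality condition of Chen and Eberlein \cite{CE}. That fact comes from the Liouville measure. For singular metrics the Liouville measure does not have full support, already on a flat surface with cone points. Our main step is to reach the geodesics which it misses.

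\begin{thmA}[Theorem \ref{duality}]\label{B}
Every geometric action on a CAT(0) manifold satisfies the duality condition.
\end{thmA}

\noindent To prove this we study the angle between a moving geodesic and a closed invariant subset of the boundary. This angle is monotone along the geodesic, and Section \ref{steady section} shows that it is constant. A measure argument treats almost every direction, a convexity argument then rules out continuous change along an arbitrary geodesic, and an induction on tangent cones rules out jumps.

In Sections \ref{flats}--\ref{periodic} we use Theorem \ref{B} and a degree argument to construct Weyl chambers at infinity and a periodic flat, to which Stadler's theorem applies. We end with the following consequences.

\begin{thmA}[Corollaries \ref{cones} and \ref{decomposition}]
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$.
\begin{enumerate}[(i)]
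\item The Tits diameter of $X$ is $\pi$ or $\infty$. It is $\pi$ if and only if some asymptotic cone of $X$ has no cut-point, if and only if $X$ is a nontrivial product or a symmetric space of higher rank.
\item $X$ is a product of a Euclidean space, a symmetric space of noncompact type, and CAT(0) manifolds whose isometry groups are discrete and contain rank one isometries.
\item $\Gamma$ is virtually abelian or contains a nonabelian free group.
\end{enumerate}
\end{thmA}

Several ingredients come from earlier work. Angles to invariant sets were used as first integrals by Eberlein and Heber \cite{EH}; see also \cite[Chapter IV]{Ba95}. The local structure theory is that of Lytchak and Nagano \cite{LN1,LN2}. Versions of Liouville's theorem for other singular spaces appear in \cite{BB95,KLP}. Flatness of generic parallel sets under the duality condition is due to Ontaneda and Ricks \cite{OR}, and the space transverse to a boundary point is due to Leeb \cite{Leeb}. The use of the enveloping semigroup and of incompressible sets follows Guralnik and Swenson \cite{GS}. The Riemannian construction of chambers and periodic flats is in \cite{BBS}. We do not prove the conjecture for spaces which are not manifolds; Section \ref{questions} describes one obstacle.

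\section{Angles and branching}

Throughout, $X$ is a proper, geodesically complete CAT(0) space. Our general references are \cite{Ba95,BH}. The boundary $\partial X$ carries the visual topology, $\angle$ is the Tits angle, and $b_\xi$ is a Busemann function of $\xi\in\partial X$. We write $\psi^\xi_t(x)$ for the point at distance $t$ from $x$ on the ray $[x,\xi)$.

A \emph{line} is a unit speed geodesic $c:\R\to X$. Its endpoints are $c^\pm$, its forward direction at time $t$ is $\dot c(t)$, and its parallel set is $P(c)$. Lines are topologized by locally uniform convergence. The map $c\mapsto c^+$ is open: if $\xi_k\to c^+$, extend the rays $[c(-t_k),\xi_k)$ to lines, where $t_k\to\infty$ slowly.

The space of directions at $x$ is $\Sigma_x$, and the tangent cone is $T_x=\cone(\Sigma_x)$. We write $\dir{xp}\in\Sigma_x$ for the direction of a point $p\in X\cup\partial X$, and $\log_x y=d(x,y)\dir{xy}$. On $T_x$ we put $\langle v,w\rangle=|v||w|\cos\angle_x(v,w)$. The Busemann function of $a\in\Sigma_x=\partial T_x$ is $-\langle\,\cdot\,,a\rangle$. For $A\subset\Sigma_x$, the set of directions at angle $\pi$ from some point of $A$ is $\Ant(A)$.

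We use the following facts. The first three are standard \cite[II.9]{BH}, and the last is in \cite[Section 5]{LN1}.

\begin{enumerate}[({A}1)]
\item The angle $\angle_x(p,q)$ is upper semicontinuous in $(x,p,q)$, and continuous in $(p,q)$ for fixed $x$. The Tits angle is lower semicontinuous.
\item For a geodesic $c$, the function $b_\xi\circ c$ is convex, with right derivative $-\cos\angle_{c(t)}(\dot c(t),\xi)$. The same holds for distance functions. Along a ray $c$ this angle increases to $\angle(c^+,\xi)$. On a ball $B$, the function $b_\xi-b_\eta$ is Lipschitz with constant $\sup_{z\in B}\angle_z(\xi,\eta)$.
\item If $\angle_x(\xi,\eta)=\angle(\xi,\eta)<\pi$, then $[x,\xi)$ and $[x,\eta)$ bound a flat sector. If $b_\xi$ is affine along a line $c$, then $\xi\in\partial P(c)$. If $\angle_x(\xi,\eta)=\pi$ for all $x$, then $\xi$ and $\eta$ are the endpoints of a factor $\R$.
\item The space $\Sigma_x$ is compact, and each of its points is the direction of a ray. The cone $T_x$ is proper and geodesically complete. For $a,v\in\Sigma_x$ there is $a'\in\Ant(a)$ with $\angle_x(a,v)+\angle_x(v,a')=\pi$. The map $\log_x$ is $1$-Lipschitz and onto, and it changes distances in the $r$-ball about $x$ by $o(r)$ as $r\to0$.
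\end{enumerate}

A CAT(0) manifold is geodesically complete, and its tangent cones are CAT(0) manifolds of the same dimension \cite[Lemma 3.1 and Corollary 3.4]{LN2}. Its key property for us is that geodesics branch in connected families. This is known \cite{DJ,Thurston}; we include the short proof.

\begin{lem}\label{connected}
Let $X$ be a CAT(0) manifold, $p\in X\cup\partial X$, $q\in X\setminus\{p\}$ and $s>0$. Then $W=\{y\mid q\in[y,p],\ d(q,y)=s\}$ is connected.
\end{lem}

\begin{proof}
Let $h$ be the distance function or a Busemann function of $p$. Put $B=\{h<h(q)+s\}$ and $K=\bigcup_{y\in W}[q,y]$. The set $K$ is compact and connected, and $X\setminus W=B\cup(X\setminus K)$.

If $z\in B\setminus K$, then $[z,p]$ misses $K$, since otherwise $z$ would lie on an extension of $[p,q]$ of length less than $s$. Pushing toward $p$ therefore deforms $B\setminus K$, within itself, into the convex set $\{h<h(q)\}$. So $B\setminus K$ is contractible, and excision gives $H_*(X\setminus W,X\setminus K)\cong H_*(B,B\setminus K)=0$. With $N=\dim X$, Alexander duality \cite[V.9]{Bredon} gives
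\[\check H^0(W)\cong H_N(X,X\setminus W)\cong H_N(X,X\setminus K)\cong\check H^0(K)\cong\mathbb Z.\qedhere\]
\end{proof}

A \emph{continuum} is a compact connected set. Hausdorff limits and inverse limits of continua are continua.

\begin{cor}\label{continua}
In a CAT(0) manifold the following sets are continua.
\begin{enumerate}[(i)]
\item The set $\Ant(a)$, for $a\in\Sigma_x$.
\item The fibers of $\log_x$.
\item The set of lines $c$ with $c^+=\xi$ and $c(0)\in K$, for $\xi\in\partial X$ and a continuum $K\subset X$.
\end{enumerate}
\end{cor}

\begin{proof}
The set in (i) is a continuous image of a set $W$ from Lemma \ref{connected}. Let $\lambda_t$ be the geodesic contraction toward $x$ by the factor $t\in(0,1)$. The maps $\lambda_t$ and $\psi^\xi_t$ are proper surjections with connected fibers, so preimages of continua under them are continua. The set in (iii) is the inverse limit of the sets $(\psi^\xi_m)^{-1}(K)$, $m\in\mathbb N$.

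For (ii), suppose that $\log_xy=\log_xy'$. The continuum $\lambda_t^{-1}([\lambda_ty,\lambda_ty'])$ contains $y$ and $y'$. Each of its points $z$ satisfies
\[t\,d(\log_xz,\log_xy)\le d(\lambda_ty,\lambda_ty')=o(t).\]
A Hausdorff limit as $t\to0$ is therefore a continuum in the fiber which contains $y$ and $y'$.
\end{proof}

\section{Steady geodesics}\label{steady section}

\begin{defn}[Steady geodesics]
Let $M\subset\partial X$ be nonempty and closed. For $v\in\Sigma_x$ put
\[f(v)=\max_{\xi\in M}\bigl(-\cos\angle_x(v,\xi)\bigr),\]
and call $\xi\in M$ \emph{extremal for $v$} if it attains the maximum. For a geodesic $c$ put $f_c(t)=f(\dot c(t))$. We call $c$ \emph{steady} if $f_c$ is constant, ignoring the final point of a segment.

The pair $(X,M)$ is \emph{extendable} if every segment $[p,q]$ with $p\ne q$ can be continued beyond $q$ by a steady ray issuing from $q$.
\end{defn}

By (A2), $f_c(t)$ is the largest right derivative at $t$ of the convex functions $b_\xi\circ c$, $\xi\in M$. Hence $f_c$ is nondecreasing. It is upper semicontinuous by (A1), and so it is right continuous. Its left limit is the largest left derivative, which for a line is
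\begin{equation}\label{left limit}
f_c(t-)=\cos\angle_{c(t)}(c^-,M).
\end{equation}

A ray or segment $c$ is steady if and only if, for some $\xi_0\in M$, the function $b_{\xi_0}\circ c$ is affine and no function $b_\xi\circ c$, $\xi\in M$, has a larger slope anywhere. In that case any point extremal for the initial direction serves as $\xi_0$. It follows that \emph{limits of steady geodesics are steady}.

\begin{lem}\label{extendable}
Let $M\subset\partial X$ be nonempty and closed.
\begin{enumerate}[(i)]
\item If, for a dense set of points $x$, every $v\in\Sigma_x$ is the initial direction of a steady ray, then $(X,M)$ is extendable.
\item If $(X,M)$ is extendable, then every direction at every point is the initial direction of a steady ray.
\item If $(X,M)$ is extendable, then so is $(T_x,A)$, where $A=\{\dir{x\xi}\mid\xi\in M\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose points $q_k\to q$ in the dense set, continue $[p,q_k]$ by a steady ray from $q_k$, and pass to a limit.

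(ii) Let $c$ be a geodesic with $c(0)=x$ and $\dot c(0)=v$. Continue $[x,c(1/k)]$ by a steady ray with endpoint $\zeta_k$. We may assume that $\zeta_k\to\zeta$. Then $[x,\zeta)$ is steady, and $\dir{x\zeta}=\lim\dir{x\zeta_k}=v$ by (A1).

(iii) By (A4), $T_x$ is the limit of the rescaled spaces $(X,k\,d)$ based at $x$. Suppose that $\xi_k\to\xi$ and $k\log_xy_k\to w$. By (A1) and (A2), the function $b_{\xi_k}-b_\xi$ is $o(1)$-Lipschitz on balls of radius $O(1/k)$ about $x$. Hence
\[k\bigl(b_{\xi_k}(y_k)-b_{\xi_k}(x)\bigr)\to-\langle w,\dir{x\xi}\rangle.\]
So limits of steady rays in the rescaled spaces are steady rays of $(T_x,A)$. Approximate a segment of $T_x$ by segments of the rescaled spaces, continue these, and pass to a limit.
\end{proof}

The group action enters this section only through the next proposition.

\begin{prop}\label{Liouville}
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$, and let $M\subset\partial X$ be nonempty, closed and $\Gamma$-invariant. Then $(X,M)$ is extendable.
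\end{prop}

\begin{proof}
Let $N=\dim X$, and let $\mu$ be the $N$-dimensional Hausdorff measure. Call $x$ \emph{regular} if $T_x$ is isometric to $\R^N$. By \cite[Theorems 1.2, 1.3 and Section 14]{LN1}, the measure $\mu$ is locally finite with full support, and almost every point is regular. Moreover, the regular points are covered by countably many bi-Lipschitz charts $\varphi$ onto open subsets of $\R^N$, whose coordinates are distance functions. At a regular point $x$, such a chart has an invertible linear differential $D_x\varphi:T_x\to\R^N$. The density of $\mu$ in the chart is $|\det D_x\varphi|^{-1}$ \cite{Kirchheim}.

For regular $x$, let $J(x,y)\geq0$ be the Jacobian at $y$ of the Lipschitz map $\log_x:X\to T_x$. By the area formula almost every fiber of $\log_x$ is finite. By Corollary \ref{continua}(ii) such a fiber is a single point. Therefore
\begin{equation}\label{area}
\int_X h(\log_xy)J(x,y)\,d\mu(y)=\int_{T_x}h(v)\,dv
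\end{equation}
for bounded Borel functions $h$ of bounded support.

We claim that $J(x,y)=J(y,x)$ almost everywhere. Use charts $a=\varphi(x)$ and $b=\varphi'(y)$, and put $H(a,b)=d(x,y)^2/2$. At regular $x$, the first variation formula gives
\[\nabla_aH=-\bigl((D_x\varphi)^{-1}\bigr)^{*}\log_xy.\]
This is Lipschitz in $b$, uniformly in $a$. So the distributional derivative $\partial_b\partial_aH$ is a bounded function, and
\[J(x,y)\,d\mu(x)\,d\mu(y)=|\det\partial_b\partial_aH|\,da\,db.\]
Distributional derivatives commute, which proves the claim.

Put $f_0(x,y)=f(\dir{xy})$ and $f_1(x,y)=\cos\angle_y(x,M)$. These are the first value and the last left limit of $f$ along $[x,y]$. Thus $f_0\le f_1$, with equality exactly when $[x,y]$ is steady. For regular $y$ we have $f_1(x,y)=f(-\dir{yx})$.

Choose a continuous function $\chi\ge0$ of compact support with $\sum_{g\in\Gamma}\chi(gx)=1$ for all $x$. Fix $r>0$, and integrate over $\{d(x,y)<r\}$ with respect to $\mu\times\mu$. Using in turn the invariance under $\Gamma$, the symmetry of $J$ together with \eqref{area}, the substitution $v\mapsto-v$, and \eqref{area} again, we obtain
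\begin{align*}
\iint\chi(x)f_1J&=\iint\chi(y)f_1J=\int\chi(y)\int_{|v|<r}f(-v/|v|)\,dv\,d\mu(y)\\
&=\int\chi(x)\int_{|v|<r}f(v/|v|)\,dv\,d\mu(x)=\iint\chi(x)f_0J.
\end{align*}
Hence $(f_1-f_0)J=0$ almost everywhere. So for almost every $x$, almost every $v\in T_x$ equals $\log_xy$ for a steady segment $[x,y]$. Passing to limits, every direction at such a point $x$ is the initial direction of a steady ray. Now apply Lemma \ref{extendable}(i).
\end{proof}

An arbitrary geodesic may leave the steady ray which has its initial direction. We show next that, to first order, the deviation does not affect $f$.

\begin{prop}\label{continuous}
Let $(X,M)$ be extendable, and let $c$ be a line. If $f_c$ is continuous, then $c$ is steady.
\end{prop}

\begin{proof}
Fix a bounded interval $I$. For $t\in I$, let $\kappa_t(s)$ be the supremum of $d(c(t+s),c'(s))$ over all rays $c'$ from $c(t)$ with initial direction $\dot c(t)$. This is a nondecreasing function of $s$.

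\textbf{Step 1.} \emph{There is a Radon measure $m$ on $\R$ such that $\kappa_t(s)\le s\,m((t,t+s))$ for $t\in I$ and $0<s\le1$.}

Let $Q$ be a finite $\frac12$-net in the closed $2$-neighborhood of $c(I)$. For $p\in Q$ put $k_p(t)=d(p,c(t))$, and let $m=2\sum_{p\in Q}k_p''$. Suppose that $y=c(t+s)$ and $y'=c'(s)$ are distinct. Extend $[y,y']$ by length $1$, and choose $p\in Q$ within $\frac12$ of the new endpoint. Then $\angle_{y'}(p,y)\ge5\pi/6$. Applying (A2) twice gives
\[k_p(t+s)\ge d(p,y')+\tfrac12d(y,y')\ge k_p(t)+s\,k_p'(t+)+\tfrac12d(y,y').\]
Hence $d(y,y')\le2s\,k_p''((t,t+s))$, as required.

\medskip
For the next two steps fix $t\in I$ with $-1<f_c(t)<1$, and shift time so that $t=0$. Write $x=c(0)$, $v=\dot c(0)$, $\kappa=\kappa_0$ and $f(v)=-\cos\theta$, where $0<\theta<\pi$. Normalize Busemann functions to vanish at $x$. The symbol $o(g(s))$ denotes a quantity bounded by $\epsilon(s)g(s)$, where $\epsilon(s)\to0$. To prove such a bound, it suffices to prove it along a subsequence of any given sequence $s\to0$.

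\textbf{Step 2.} \emph{If $\xi_0$ is extremal for $v$, then $0\le b_{\xi_0}(c(s))+s\cos\theta=o(\kappa(s))$.}

The lower bound is convexity. Put $\alpha=(\pi-\theta)/2$, $y=c(s)$ and $\theta_s=\angle_y(\dot c(s),\xi_0)$. Then $\theta_s\to\theta$. For small $s$, (A4) provides $\eta_s\in\partial X$ with
\[\angle_y(\dot c(s),\eta_s)=\alpha,\qquad\angle_y(\xi_0,\eta_s)=\theta_s+\alpha<\pi.\]
We may assume that $\eta_s\to\eta_0$. By (A1) and (A2), we have $\angle_x(\xi_0,\eta_0)\ge\theta+\alpha$ and $\angle_x(v,\eta_0)\le\alpha$. So both are equalities, and $v$ lies on the geodesic of $\Sigma_x$ from $\dir{x\xi_0}$ to $\dir{x\eta_0}$. By the triangle inequality, $\xi_0$ is extremal for $\dir{x\eta_0}$.

Let $[x,\eta)$ be a steady ray with initial direction $\dir{x\eta_0}$. Then $b_{\xi_0}$ is affine on this ray, so $\angle(\xi_0,\eta)=\theta+\alpha$. By (A3), the rays $[x,\xi_0)$ and $[x,\eta)$ bound a flat sector. The sector contains a ray $c'$ with initial direction $v$. For $y'=c'(s)$ we have
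\[b_{\xi_0}(y')=-s\cos\theta,\qquad b_\eta(y')=-s\cos\alpha\le b_\eta(y),\qquad d(x,y')=d(x,y).\]

We may assume that $y'\neq y$. Put $w=\dir{yy'}$. By convexity, the last two relations give $\angle_y(w,\eta)\le\pi/2$ and $\angle_y(w,x)\le\pi/2$. The second inequality implies $\angle_y(w,\dot c(s))\ge\pi/2$. Since $\angle_x(\eta,\eta_0)=0$, (A1) gives $\angle_y(\eta,\eta_s)\to0$. Thus $\cos\angle_y(w,\eta_s)\ge-o(1)$.

The function $\langle w,\cdot\,\rangle$ is concave and homogeneous on $T_y$. Restricting it to the flat sector between $\dir{y\xi_0}$ and $\dir{y\eta_s}$, we obtain
\begin{align*}
0&\ge\sin(\theta_s+\alpha)\cos\angle_y(w,\dot c(s))\\
&\ge\sin\alpha\,\cos\angle_y(w,\xi_0)+\sin\theta_s\,\cos\angle_y(w,\eta_s).
\end{align*}
Hence $\cos\angle_y(w,\xi_0)\le o(1)$. By (A2), $b_{\xi_0}(y)\le b_{\xi_0}(y')+o(1)\,d(y,y')$, which proves the claim.

\textbf{Step 3.} \emph{We have $s\,(f_c(s)-f_c(0))=o(\kappa(2s))$.}

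Let $\xi_s$ be extremal for $\dot c(s)$. We may assume that $\xi_s\to\xi_0$. By (A1) and the monotonicity of $f_c$, the point $\xi_0$ is extremal for $v$. The function $b_{\xi_s}-b_{\xi_0}$ is $o(1)$-Lipschitz on the closed $2s$-ball about $x$.

Let $\rho$ be a steady ray with initial direction $v$, so that $b_{\xi_0}(\rho(r))=-r\cos\theta$. For $r=s$ and $r=2s$, Step 2 gives
\[b_{\xi_s}(c(r))-b_{\xi_s}(\rho(r))=b_{\xi_0}(c(r))-b_{\xi_0}(\rho(r))+o(\kappa(r))=o(\kappa(2s)).\]
Therefore
\begin{align*}
s\,f_c(s)&\le b_{\xi_s}(c(2s))-b_{\xi_s}(c(s))\\
&=b_{\xi_s}(\rho(2s))-b_{\xi_s}(\rho(s))+o(\kappa(2s))\le s\,f_c(0)+o(\kappa(2s)).
\end{align*}

\textbf{Step 4.} Let $\nu$ be the Stieltjes measure of $f_c$. It has no atoms, and it vanishes on the intervals $\{f_c=\pm1\}$. Fix $\epsilon>0$. For $0<\delta<1$, let $I_\delta$ be the set of $t\in I$ such that
\[\nu((t,t+s])\le\epsilon\,m((t,t+2s))\qquad\text{for all }s\in(0,\delta].\]
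By Steps 1 and 3, as $\delta\to0$ the sets $I_\delta$ increase to a set containing $I\cap\{-1<f_c<1\}$.

If $I_\delta$ meets $[j\delta,(j+1)\delta)$, let $t$ decrease to the infimum of the intersection. This shows that the intersection has outer $\nu$-measure at most $\epsilon\,m([j\delta,(j+3)\delta))$. Summing over $j$, the outer measure of $I_\delta$ is at most $3\epsilon\,m(I')$, where $I'$ is the $3$-neighborhood of $I$. Letting $\delta\to0$ and then $\epsilon\to0$ gives $\nu(I)=0$.
\end{proof}

It remains to exclude jumps of $f_c$.

\begin{lem}\label{double antipodes}
Let $A=\{\dir{x\xi}\mid\xi\in M\}$. If $\Ant(\Ant(A))\subset A$, then $f_c$ is continuous at $0$ for every line $c$ with $c(0)=x$.
\end{lem}

\begin{proof}
Put $u=\dir{xc^-}$ and $v=\dot c(0)$. Choose $a\in A$ with $\theta=\angle_x(v,a)$ maximal, so that $f_c(0)=-\cos\theta$. By (A4) there is $a'\in\Ant(a)$ with $\angle_x(v,a')=\pi-\theta$, and then $\angle_x(u,a')\ge\theta$. By (A4) again, there is $a''\in\Ant(a')\subset A$ with $\angle_x(u,a'')\le\pi-\theta$. Now \eqref{left limit} gives $f_c(0-)\ge f_c(0)$.
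\end{proof}

\begin{prop}\label{all steady}
If $X$ is a CAT(0) manifold and $(X,M)$ is extendable, then every line is steady.
\end{prop}

\begin{proof}
Consider $(X,M)$ and all pairs obtained from it by repeatedly passing to tangent cones as in Lemma \ref{extendable}(iii). They are extendable CAT(0) manifolds of the same dimension. By Proposition \ref{continuous}, it suffices to show that no function $f_c$ has a jump in any of them.

Suppose otherwise. Among all points of these spaces at which a jump occurs, choose $y$ so that the Euclidean factor of $T_y$ has the largest possible dimension $j$. Write $T_y=\R^j\times\cone(\Sigma)$, and let $A\subset\Sigma_y$ be the associated closed set. The tangent cone of $T_y$ at a point outside the \emph{spine} $\R^j\times\{0\}$ splits off $\R^{j+1}$. By the choice of $y$ and Proposition \ref{continuous}, every line of $(T_y,A)$ which misses the spine is steady. We will deduce that $\Ant(\Ant(A))\subset A$, contradicting Lemma \ref{double antipodes}.

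A direction tangent to the spine has a unique antipode, so we need only consider the other directions. In particular, we may assume that $\Sigma\ne\emptyset$. Fix $z\in\R^j$ with $r=\sqrt{1-|z|^2}>0$. For $a\in\Sigma$, the antipodes of $(z,ra)$ are the directions $(-z,ra')$, where $a'$ is an antipode of $a$ in $\Sigma$. From now on, $\Ant$ refers to $\Sigma$. Put $A_z=\{a\in\Sigma\mid(z,ra)\in A\}$. We must show that $\Ant(\Ant(A_z))\subset A_z$.

Each set $\Ant(a)\subset\Sigma$ is connected, by Corollary \ref{continua}(i). If $\Sigma$ were disconnected, it would therefore have exactly two components, neither of which contains an antipodal pair. By (A4) each component would be a point. Then $\cone(\Sigma)=\R$, contrary to the definition of $j$. So $\Sigma$ is connected. Let $\delta$ be its length metric; the angle metric is $\min\{\delta,\pi\}$. We claim that
\begin{equation}\label{exact}
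a'\in\Ant(A_z)\ \text{ and }\ \delta(u,a')=\pi\quad\Longrightarrow\quad u\in A_z.
\end{equation}
Let $c$ be the line through the origin of $T_y$ with $c(-1)=(z,ru)$ and $c(1)=(-z,ra')$. The cone over a geodesic from $u$ to $a'$ is a flat half-plane. Translating $c$ into this half-plane exhibits it as a limit of lines which miss the spine, so $c$ is steady. Since $a'\in\Ant(A_z)$, we have $f_c(0)=1$. Thus $f_c(0-)=1$, and \eqref{left limit} gives $(z,ru)\in A$. This proves \eqref{exact}.

Now suppose that $a'\in\Ant(A_z)$ and $u\in\Ant(a')\setminus A_z$. Let $a$ be a point of $A_z$ which is $\delta$-nearest to $u$, and join $u$ to $a$ by a geodesic. The half-open segment $[u,a)$ misses $A_z$. By \eqref{exact} and continuity, $\delta(\cdot,a')>\pi$ on this segment. Hence $a'\in\Ant(a)$.

Choose $u_1\in[u,a)$ with $\delta(u_1,a)<\pi$. By (A4) there is $a''\in\Ant(a)$ with $\delta(u_1,a'')<\pi$, whereas $\delta(u_1,a')>\pi$. The connected set $\Ant(a)\subset\Ant(A_z)$ therefore contains a point at distance exactly $\pi$ from $u_1$. By \eqref{exact}, $u_1\in A_z$, a contradiction.
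\end{proof}

\section{The duality condition}

From here through Section \ref{periodic}, $X$ is a CAT(0) manifold with a geometric action of $\Gamma$.

\begin{defn}[Duality]
Points $\xi,\eta\in\partial X$ are \emph{dual} if there are $g_k\in\Gamma$ such that $g_kx\to\xi$ and $g_k^{-1}x\to\eta$ for some, hence every, $x\in X$. The set $D(\xi)$ of points dual to $\xi$ is closed and $\Gamma$-invariant. The action satisfies the \emph{duality condition} if the endpoints of every line are dual.
\end{defn}

\begin{thm}\label{duality}
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$.
\begin{enumerate}[(i)]
\item If $M\subset\partial X$ is nonempty, closed and $\Gamma$-invariant, then $\angle_x(\xi,M)=\angle(\xi,M)$ for all $x\in X$ and $\xi\in\partial X$.
\item The action satisfies the duality condition.
\item If $\zeta\in\overline{\Gamma\xi}$, then $\xi\in\overline{\Gamma\zeta}$.
\end{enumerate}
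\end{thm}

\begin{proof}
(i) Let $c$ be a line with $c(0)=x$ and $c^+=\xi$. By Propositions \ref{Liouville} and \ref{all steady}, the reverse of $c$ is steady. By \eqref{left limit}, the angle $\angle_{c(t)}(\xi,M)$ is a constant $\alpha$, and clearly $\alpha\le\angle(\xi,M)$. Let $\zeta_t\in M$ realize this angle at time $t$, and let $\zeta$ be an accumulation point of $\zeta_t$ as $t\to\infty$. By (A1) and (A2), $\angle_{c(s)}(\xi,\zeta)\le\alpha$ for every $s$. Thus $\angle(\xi,\zeta)\le\alpha$.

(ii) Given a line $c$, choose $t_k\to\infty$ and $g_k\in\Gamma$ such that the lines $g_k^{-1}c(t_k+\cdot)$ converge to a line $c_0$. Then $g_kc_0(0)\to c^+$ and $g_k^{-1}c(0)\to c_0^-$. Hence $c_0^-\in D(c^+)$. By (i) and (A1),
\[\angle\bigl(c^-,D(c^+)\bigr)\le\angle_{c(t_k)}(c^-,g_kc_0^-)=\angle_{g_k^{-1}c(t_k)}(g_k^{-1}c^-,c_0^-)\to0.\]
As $D(c^+)$ is closed, it contains $c^-$.

(iii) The function $\angle(\cdot,\overline{\Gamma\zeta})$ is $\Gamma$-invariant, and it is continuous by (i) and (A1). So it is constant on $\overline{\Gamma\xi}$. It vanishes at $\zeta$, and hence at $\xi$.
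\end{proof}

\section{Generic flats}\label{flats}

For $\xi\in\partial X$, put $\rho_\xi(y,z)=\lim_{t\to\infty}d(\psi^\xi_ty,\psi^\xi_tz)$. This pseudometric is at most $d$, and it equals $d$ on $P(c)$ whenever $c^+=\xi$.

Suppose that $t_k\to\infty$, $g_k\in\Gamma$, and that the geodesics $t\mapsto g_k\psi^\xi_{t_k+t}(x)$ converge to a line $c$. Then a subsequence of the maps $g_k\psi^\xi_{t_k}$ converges to a map $\iota:X\to P(c)$ satisfying
\begin{equation}\label{iota}
\iota(x)=c(0),\qquad d(\iota y,\iota z)=\rho_\xi(y,z),\qquad b_{c^+}\circ\iota-b_\xi\text{ is constant}.
\end{equation}
By cocompactness, such sequences exist for some line $c$. Writing $P(c)=\R\times Y_\xi$, we obtain a proper CAT(0) space $Y_\xi$ and a map $p_\xi:X\to Y_\xi$ with
\begin{equation}\label{transverse}
\rho_\xi(y,z)^2=\bigl(b_\xi(y)-b_\xi(z)\bigr)^2+d(p_\xi y,p_\xi z)^2.
\end{equation}

Fix a countable dense set $X_0\subset X$.

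\begin{lem}\label{recurrence}
There is a residual set $\Omega\subset\partial X$ with the following property. If $\xi\in\Omega$, $x\in X_0$, and $c$ is any line with $c^+=\xi$, then there are $t_k\to\infty$ and $g_k\in\Gamma$ such that the geodesics $t\mapsto g_k\psi^\xi_{t_k+t}(x)$ converge to $c$.
\end{lem}

\begin{proof}
Fix $x,p,q\in X_0$ and positive rationals $\epsilon,L$. Let $V$ be the set of $\xi$ such that $d(\psi^\xi_sp,q)<\epsilon$ for some $s>0$. Let $V'$ be the set of $\xi$ for which there are $g\in\Gamma$ and $L<t<t'$ with $d(\psi^\xi_tx,gp)<\epsilon$ and $d(\psi^\xi_{t'}x,gq)<\epsilon$. The set $V'$ is open.

We claim that $V\subset\overline{V'}$. Given $\xi\in V$ and $s$ as above, extend $[p,\xi)$ to a line $c$ with $c(0)=p$. By duality, there are $g_k$ with $g_kx\to\xi$ and $g_k^{-1}x\to c^-$. The segments $[g_k^{-1}x,c(s)]$ converge to $c|_{(-\infty,s]}$. So, for large $k$, any ray extending $[x,g_kc(s)]$ ends in $V'$. These endpoints converge to $\xi$, proving the claim.

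Thus $V\setminus V'$ is nowhere dense. Let $\Omega$ be the complement of the countably many sets $V\setminus V'$. Given $\xi\in\Omega$ and $c$, we obtain the conclusion by taking $p$ and $q$ within $\epsilon/2$ of $c(-L)$ and $c(L)$, and letting $L\to\infty$ and $\epsilon\to0$.
\end{proof}

The function $c\mapsto d(x,P(c))$ is lower semicontinuous, so it is continuous at a residual set of lines. Call $c$ \emph{generic} if $c^+\in\Omega$ and these functions are continuous at $c$ for all $x\in X_0$, hence for all $x\in X$. Since $c\mapsto c^+$ is open, generic lines are dense. The first assertion of the next proposition is due to Ontaneda and Ricks \cite{OR}. We give a proof because we also need the second.

\begin{prop}\label{generic}
If $c$ is generic, then $P(c)$ is a flat. Moreover, there is a $1$-Lipschitz retraction $r:X\to P(c)$ which preserves $b_{c^+}$ and restricts to an isometry $P(c')\to P(c)$ for every line $c'$ ending at $c^+$.
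\end{prop}

\begin{proof}
Put $\xi=c^+$. By Lemma \ref{recurrence} and the Arzel\`a--Ascoli theorem, a map $\iota$ satisfying \eqref{iota} exists for every $x\in X$ and every line ending at $\xi$. Recall that an isometric self-embedding of a proper space is onto if it fixes a point.

Taking $x=c(0)$, we see that $\iota|_{P(c)}$ is an isometry of $P(c)$. Put $r=(\iota|_{P(c)})^{-1}\circ\iota$. This retraction preserves $b_\xi$, and $d(ry,rz)=\rho_\xi(y,z)$. If $r'$ is the corresponding retraction for $c'$, then $r\circ r'=r$. Hence $r$ maps $P(c')$ isometrically onto $P(c)$.

For $x\in P(c)$, we obtain isometric self-embeddings of $P(c)$ taking $x$ to $c(0)$ and, using the parallel line through $x$, taking $c(0)$ to $x$. Their composition is onto. So $P(c)$ is homogeneous.

Write $P(c)=\R\times Y$. Let $\gamma$ be a line in $Y$ through the point corresponding to $c$. Rotating $c$ in the plane $\R\times\gamma$ gives lines $c_\epsilon\to c$ which are not parallel to $c$. By genericity, each $x\in P(c)$ is a limit of points $x_\epsilon\in P(c_\epsilon)$. The line through $x_\epsilon$ parallel to $c_\epsilon$ has bounded, hence constant, distance from $P(c)$. Its projection to $P(c)$ is therefore a line parallel to $c_\epsilon$ \cite[II.2.12]{BH}, and the further projection to $Y$ is a line parallel to $\gamma$. Letting $\epsilon\to0$, we conclude that $Y$ is the parallel set of $\gamma$.

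Now split off the Euclidean factor, $P(c)=\R^m\times Y'$. The space $Y'$ is homogeneous. If it were unbounded, it would contain a line through every point, and by the last paragraph it would split off $\R$. So $Y'$ is bounded. Its circumcenter is fixed by all isometries, so it is a point.
\end{proof}

Let $n$ be the least dimension of the parallel set of a generic line. Since generic lines are dense, \emph{every line lies in an $n$-flat}. Fix a generic line $c_0$ such that $F=P(c_0)$ has dimension $n$. We assume that $n\ge2$ until the proof of Theorem \ref{rank rigidity}.

\begin{defn}[Parametrized flats]
Let $\F_0$ be the set of isometric embeddings $\sigma:\R^n\to X$ whose image is the parallel set of some line, and let $\F$ be its closure. For $\sigma\in\F$ and $v\ne0$, let $\ell_{\sigma,v}$ be the line $t\mapsto\sigma(tv/|v|)$, and let $\sigma[v]$ be its forward endpoint. For $x\in X$, put $B^\sigma_x(0)=0$ and
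\[B^\sigma_x(v)=|v|\bigl(b_{\sigma[v]}(x)-b_{\sigma[v]}(\sigma(0))\bigr).\]
If $v$ is a unit vector, $\xi=\sigma[v]$, and $e\perp v$ is a unit vector, then $t\mapsto p_\xi\sigma(te)$ is a line in $Y_\xi$. Put
\[h^\sigma_{v,e}(x)=\lim_{t\to\infty}\bigl(d(p_\xi x,p_\xi\sigma(te))-t\bigr).\]
\end{defn}

\begin{lem}\label{convex}
Let $\sigma\in\F$. The functions $B^\sigma_x$ are convex, and for $t\ge0$,
\begin{equation}\label{lower}
B^\sigma_x(v+te)\ge B^\sigma_x(v)+t\,h^\sigma_{v,e}(x).
\end{equation}
If $\sigma\in\F_0$, then $P(\ell_{\sigma,v})=\im\sigma$ for almost every $v$.
\end{lem}

\begin{proof}
By the CAT(0) inequality, $v\mapsto d(x,\sigma(v))^2-|v|^2$ is convex. Hence so is
\[B^\sigma_x(v)=\lim_{t\to\infty}\frac{d(x,\sigma(tv))^2-t^2|v|^2}{2t}.\]
By \eqref{transverse}, the map $(-b_\xi,p_\xi):X\to\R\times Y_\xi$ is $1$-Lipschitz and is isometric on $\im\sigma$. So the Busemann function of the ray $s\mapsto\sigma(s(v+te))$ is at least the Busemann function of its image, composed with this map. That is \eqref{lower}.

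For almost every unit vector $v$, all the functions $B^\sigma_x$ with $x\in X_0$ are differentiable at $v$. For such $v$, \eqref{lower} gives $h^\sigma_{v,e}+h^\sigma_{v,-e}\le0$ on $X_0$, and hence on $X$. Restrict this inequality to $P(\ell_{\sigma,v})$. The two terms become the Busemann functions of the ends of the line $\ell_{\sigma,e}$. Thus $P(\ell_{\sigma,v})\subset P(\ell_{\sigma,e})$, and each point of $P(\ell_{\sigma,v})$ lies in a plane parallel to $\sigma(\R v+\R e)$.

If $\sigma\in\F_0$, then $\im\sigma=P(\ell_{\sigma,v_1})$ for some $v_1$. Choosing $e$ with $v_1\in\R v+\R e$ gives $P(\ell_{\sigma,v})\subset\im\sigma$. The reverse inclusion is clear.
\end{proof}

\begin{defn}[Admissible triples]
Let $\sigma\in\F$, let $v$ be a unit vector, and let $\Pi:X\to\R^n$ be $1$-Lipschitz. A \emph{section} of $\Pi$ is an element $\sigma'\in\F$ with $\Pi\circ\sigma'=\id$. The triple $(\sigma,v,\Pi)$ is \emph{admissible} if the following hold.
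\begin{enumerate}[(a)]
\item $\sigma$ is a section, and $-\langle\Pi x,v\rangle=B^\sigma_x(v)$ for all $x\in X$.
\item For every line $c$ ending at $\sigma[v]$, there is a continuum of sections which contains $\sigma$ and a section whose image contains $c$, and all of whose members meet the segment $[\sigma(0),c(0)]$.
\end{enumerate}
By (a), every section $\sigma'$ satisfies $\sigma'[v]=\sigma[v]$.
\end{defn}

Below, $\partial_w$ denotes the one-sided directional derivative.

\begin{lem}\label{derivative}
Let $\sigma\in\F$, and let $v$ be a unit vector. For each $w\in\R^n$, there is an admissible triple $(\sigma,v,\Pi)$ such that $\partial_wB^\sigma_x(v)=-\langle\Pi x,w\rangle$ for all $x\in X$. If $e\perp v$ is a unit vector, then $\partial_eB^\sigma_x(v)=h^\sigma_{v,e}(x)$.
\end{lem}

\begin{proof}
We first observe that limits of admissible triples $(\sigma_k,v_k,\Pi_k)$ are admissible. Condition (a) clearly passes to limits. For (b), approximate $c$ by lines $c_k$ ending at $\sigma_k[v_k]$. The continua associated with the $c_k$ lie in a compact subset of $\F$, and we take a Hausdorff limit. By the Arzel\`a--Ascoli theorem, the set of pairs $(\sigma,v)$ which belong to an admissible triple is therefore closed. We show that it contains all pairs.

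Suppose first that $\ell_{\sigma,v}$ is generic and has parallel set $\im\sigma$. Put $\Pi=\sigma^{-1}\circ r$, with $r$ as in Proposition \ref{generic}. Each line $c'$ ending at $\sigma[v]$ determines the section $(\Pi|_{P(c')})^{-1}$. This is the only section whose image contains $c'$, so it depends continuously on $c'$. Corollary \ref{continua}(iii), applied to the segment $[\sigma(0),c(0)]$, gives (b).

Suppose next only that $P(\ell_{\sigma,v})=\im\sigma$. Approximate $\ell_{\sigma,v}$ by generic lines. Their parallel sets are flats of dimension at least $n$, and they can accumulate only inside $\im\sigma$. So they are eventually $n$-flats converging to $\im\sigma$, and $(\sigma,v)$ is a limit of pairs of the first kind. By Lemma \ref{convex}, pairs of the second kind are dense among all pairs.

Now fix a unit vector $e\perp v$. For $t>0$, choose $\Pi_t$ admissible for $\sigma$ and the unit vector in the direction of $v+te$. Then $-\langle\Pi_tx,v+te\rangle=B^\sigma_x(v+te)$. Since $\Pi_t$ is $1$-Lipschitz and has the section $\sigma$, we also have $-\langle\Pi_tx,v\rangle\le B^\sigma_x(v)$. Hence
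\[-t\langle\Pi_tx,e\rangle\ge B^\sigma_x(v+te)-B^\sigma_x(v).\]
Let $\Pi$ be a subsequential limit of $\Pi_t$ as $t\to0$. Then $(\sigma,v,\Pi)$ is admissible, and by \eqref{lower},
\[-\langle\Pi x,e\rangle\ge\partial_eB^\sigma_x(v)\ge h^\sigma_{v,e}(x).\]

Put $\xi=\sigma[v]$. Condition (a) forces $\Pi(\psi^\xi_tx)=\Pi x+tv$, so $\Pi$ is $1$-Lipschitz for $\rho_\xi$. By \eqref{transverse}, we get $|\langle\Pi x-\Pi y,e\rangle|\le d(p_\xi x,p_\xi y)$. Taking $y=\sigma(te)$ and letting $t\to\infty$ gives $-\langle\Pi x,e\rangle\le h^\sigma_{v,e}(x)$. So equality holds throughout. Finally, for $w=av+se$ with $s\ge0$, homogeneity gives
\begin{equation}\label{homogeneous}
\partial_wB^\sigma_x(v)=a\,B^\sigma_x(v)+s\,h^\sigma_{v,e}(x)=-\langle\Pi x,w\rangle.\qedhere
\end{equation}
\end{proof}

Choose $\sigma_0\in\F_0$ with image $F$ and a unit vector $v_0$ such that $\ell_{\sigma_0,v_0}=c_0$. Let $o_0=\sigma_0(0)$, and let $o_1,\dots,o_n$ be the images of the standard basis. Define a continuous map $\Phi:\partial X\to\R^n$ by
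\[\Phi(\xi)=\bigl(b_\xi(o_0)-b_\xi(o_i)\bigr)_{i=1}^n.\]
By (A2), it is Lipschitz for the Tits angle. For $\sigma\in\F$, put
\[\Phi_\sigma(v)=|v|\,\Phi(\sigma[v])=\bigl(B^\sigma_{o_0}(v)-B^\sigma_{o_i}(v)\bigr)_{i=1}^n.\]
The next proposition says that the boundary of a flat cannot be folded up near $c_0^+$, however far the flat is from $o_0$.

\begin{prop}\label{no folding}
There is an open neighborhood $U$ of $c_0^+$ with the following property. Let $\sigma\in\F$ and $0<r<1$. If $\sigma[v]\in U$ for all $v$ in the closed ball $K$ of radius $r$ about $v_0$, then $\Phi_\sigma(K)$ contains the open ball of radius $r/3$ about $\Phi_\sigma(v_0)$.
\end{prop}

\begin{proof}
Let $\epsilon>0$ be small, depending only on $n$. The only $n$-flat containing $c_0$ is $F$. So $c_0$ has an open neighborhood $\mathcal U$ such that every $n$-flat containing a line of $\mathcal U$ passes within $\epsilon$ of each of $o_0,\dots,o_n$. Let $U=\{c^+\mid c\in\mathcal U\}$, an open set.

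For a $1$-Lipschitz map $\Pi:X\to\R^n$, define a linear map $L_\Pi$ by
\[L_\Pi w=\bigl(\langle\Pi o_i-\Pi o_0,w\rangle\bigr)_{i=1}^n.\]
Suppose that the image of $\sigma'\in\F$ contains a line of $\mathcal U$. Choose $z_i\in\R^n$ with $d(\sigma'(z_i),o_i)\le\epsilon$. The vectors $z_i-z_0$ are nearly orthonormal, and $|\Pi o_i-z_i|\le\epsilon$ whenever $\sigma'$ is a section of $\Pi$. So there is an orthogonal map $O$, depending only on $\sigma'$, such that
\begin{equation}\label{orthogonal}
\|L_\Pi-O\|\le\tfrac12\quad\text{for every $\Pi$ of which $\sigma'$ is a section.}
\end{equation}

Fix a unit vector $v$ and a line $c\in\mathcal U$. For $\sigma\in\F$ with $\sigma[v]=c^+$, put $D_\sigma(w)=\partial_w\Phi_\sigma(v)$. This is a positively homogeneous map $\R^n\to\R^n$. By \eqref{homogeneous}, it is jointly continuous in $\sigma$ and $w$, because Busemann functions of $Y_{c^+}$ depend continuously on their rays.

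By Lemma \ref{derivative}, for each $w$ we have $D_\sigma(w)=L_\Pi w$ for some admissible triple $(\sigma,v,\Pi)$. By condition (b), this map $\Pi$ has a section whose image contains $c$. So \eqref{orthogonal} gives
\[|D_\sigma(w)|\ge\tfrac12|w|.\]
In particular, $D_\sigma$ has a degree as a self-map of $\R^n\setminus\{0\}$. If the image of $\sigma$ itself contains $c$, then \eqref{orthogonal} gives $|D_\sigma(w)-Ow|\le\frac12|w|$ for a single orthogonal map $O$, and the degree is $\pm1$. By (b), every $\sigma$ with $\sigma[v]=c^+$ is joined to such a section by a continuum, along which the degree is constant. Hence $D_\sigma$ is onto. By homogeneity, the same conclusions hold at every $v\neq0$ with $\sigma[v]\in U$.

Now let $\sigma$ and $K$ be as in the statement, and let $|z-\Phi_\sigma(v_0)|<r/3$. The function
\[v\mapsto|\Phi_\sigma(v)-z|+\tfrac13|v-v_0|\]
attains its minimum over $K$ at an interior point $v$. If $\Phi_\sigma(v)\ne z$, choose $w$ with $\partial_w\Phi_\sigma(v)=z-\Phi_\sigma(v)$. Then $|w|\le2|z-\Phi_\sigma(v)|$, so the function strictly decreases in the direction $w$. This contradiction shows that $\Phi_\sigma(v)=z$.
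\end{proof}

\section{Chambers}

In this section we assume that $n\ge2$ and that $X$ has no Euclidean factor.

Let $E$ be the closure of the image of $\Gamma$ in the compact space of all maps $\partial X\to\partial X$, with the topology of pointwise convergence. Then $E$ is closed under composition, and $E\xi=\overline{\Gamma\xi}$ for every $\xi$. By (A1), the elements of $E$ are $1$-Lipschitz for the Tits angle. So they are equicontinuous on the round sphere $\partial F$, where pointwise convergence is therefore uniform.

\begin{lem}\label{pulling}
\begin{enumerate}[(i)]
\item For every line $c$ with $c(0)=x$ and every $\zeta\in\partial X$, there is $T\in E$ with
\[\angle(Tc^+,T\zeta)\le\pi-\angle_x(c^-,\zeta)\le\angle_x(c^+,\zeta).\]
\item Some $R\in E$ maps $\partial X$ into $\partial F$ and restricts to an isometry of $\partial F$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose $t_k\to\infty$ and $g_k$ such that the lines $g_kc(-t_k+\cdot)$ converge to a line $c_1$. Let $T$ be an accumulation point of $(g_k)$, so that $Tc^+=c_1^+$. On $(-\infty,0)$, the slope of $b_\zeta\circ c$ is at most $\cos\angle_x(c^-,\zeta)$. The same bound holds for $b_{T\zeta}\circ c_1$ on all of $\R$. Now use (A2) and the triangle inequality.

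(ii) Take $g_k$ and $t_k$ from Lemma \ref{recurrence} for the line $c_0$. Pass to a subsequence defining a map $\iota$ as in \eqref{iota}, and let $R$ be an accumulation point of $(g_k)$. For each $\zeta$, the slope of $b_\zeta$ along a ray to $c_0^+$ converges. So $b_{R\zeta}$ is affine along $c_0$, and $R\zeta\in\partial F$ by (A3). The flow toward $c_0^+$ acts on $F$ by translations. Hence $R|_{\partial F}$ is induced by the isometry $\iota|_F$ of $F$.
\end{proof}

\begin{defn}[Rigid sets]
A set $C\subset\partial X$ is \emph{rigid} if $\angle_x(\xi,\eta)=\angle(\xi,\eta)$ for all $\xi,\eta\in C$ and all $x\in X$.
\end{defn}

Since $\angle_x$ is continuous, each $T\in E$ maps a rigid set isometrically onto a rigid set. Conversely, by Lemma \ref{pulling}(i), a set on which every $T\in E$ is isometric is rigid. Since $R$ is $1$-Lipschitz, it suffices to check this for $T$ in the closed subset
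\[S=\{T\in E\mid T(\partial X)\subset\partial F\},\]
which contains $RE$.

Choose $u\in S$ minimizing the continuous function
\[T\mapsto\iint_{\partial F\times\partial F}\angle(T\xi,T\eta)\,d\xi\,d\eta,\]
and put $\Delta=u(\partial F)$. For $T\in S$ we have $Tu\in S$. By minimality, the $1$-Lipschitz map $T$ is isometric on $\Delta$. So $\Delta$ is a compact rigid subset of $\partial F$. Replacing $u$ by $uR$, we may assume that $u(\partial X)=u(\partial F)=\Delta$.

\begin{defn}[Chambers]
A \emph{chamber} is a rigid subset of $\partial X$ which is isometric to $\Delta$ in the Tits angle.
\end{defn}

Elements of $E$ map chambers isometrically onto chambers. The map $u$ embeds each rigid set isometrically in the compact space $\Delta$. It therefore maps each chamber onto $\Delta$, and chambers are maximal rigid sets. Every $\zeta\in\partial X$ lies in a chamber, since Theorem \ref{duality}(iii) gives $T\in E$ with $\zeta=Tu\zeta\in T\Delta$.

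\begin{prop}\label{polytope}
The set $\Delta$ is a convex polytope in $\partial F$ with nonempty interior and without antipodal points. The sphere $\partial F$ is a finite union of chambers. If two chambers lie in the boundary of an $n$-flat and their interiors in that sphere meet, then they are equal.
\end{prop}

\begin{proof}
By (A3), $\Delta$ has no antipodal points, as $X$ has no Euclidean factor. Each $T\in S$ agrees on $\Delta$ with an isometry of $\partial F$. Being $1$-Lipschitz, it also agrees with that isometry on every arc joining two points of $\Delta$. By maximality, such arcs lie in $\Delta$. So $\widehat\Delta=\{0\}\cup\{w\ne0\mid\sigma_0[w]\in\Delta\}$ is a closed convex cone in $\R^n$ which contains no line.

By Theorem \ref{duality}(iii), there is $g\in\Gamma$ with $gu(c_0^+)\in U$. Choose a closed ball $K$ of radius $r<1$ about $v_0$ such that $gu(\sigma_0[v])\in U$ for all $v\in K$. Choose $g_k\in\Gamma$ converging to $gu$ uniformly on $\partial F$. For large $k$, Proposition \ref{no folding} applies to $g_k\sigma_0$. Passing to the limit, the image of $K$ under $v\mapsto|v|\,\Phi(gu(\sigma_0[v]))$ contains a ball of radius $r/3$. This image lies in the image of $\widehat\Delta$ under the Lipschitz map $w\mapsto|w|\,\Phi(g\sigma_0[w])$. Hence $\widehat\Delta$ has positive measure, and so it has nonempty interior.

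Suppose that chambers $C$ and $C'$ lie in the boundary of an $n$-flat and that their interiors meet. On each of them, a given $T\in S$ agrees with an isometry of that sphere onto $\partial F$. The two isometries agree on an open set, so they coincide. Thus $C\cup C'$ is rigid, and $C=C'$.

The chambers contained in $\partial F$ cover it, since $R$ maps $\partial X$ onto $\partial F$. They have disjoint interiors and the same positive volume, so there are finitely many. For each chamber in $\partial F$ other than $\Delta$, choose a closed hemisphere which contains $\Delta$ and misses the interior of that chamber. The intersection of these hemispheres is $\Delta$.
\end{proof}

The isometry group $G$ of the polytope $\Delta$ is finite. Give $\Delta/G$ the quotient metric $d$, and define the \emph{type} $\tau(\zeta)\in\Delta/G$ to be the class of $u\zeta$. If $\zeta$ lies in a chamber $C$, then any isometry $C\to\Delta$ may be used in place of $u$ to compute $\tau(\zeta)$. Hence $\tau\circ T=\tau$ for all $T\in E$. The map $\tau$ is $1$-Lipschitz for the Tits angle. So Lemma \ref{pulling}(i) gives, for every line $c$ with $c(0)=x$ and every $\zeta\in\partial X$,
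\begin{equation}\label{type}
d\bigl(\tau(c^+),\tau(\zeta)\bigr)\le\pi-\angle_x(c^-,\zeta)\le\angle_x(c^+,\zeta).
\end{equation}
In particular, $\tau$ is continuous in the visual topology.

\section{Periodic flats and rank rigidity}\label{periodic}

A flat is \emph{periodic} if some group of isometries of $X$ preserves it and acts on it geometrically.

\begin{prop}\label{closing}
If $n\ge2$ and $X$ has no Euclidean factor, then $X$ contains a periodic $n$-flat which bounds no flat $(n+1)$-dimensional half-space.
\end{prop}

\begin{proof}
By Lemma \ref{convex} and Proposition \ref{polytope}, we can choose a line $c\subset F$ through $o=o_0$ with the following properties. Its parallel set is $F$. Each of its endpoints $\xi=c^+$ and $\eta=c^-$ is an interior point of a chamber in $\partial F$, and is fixed by no nontrivial isometry of that chamber.

By duality, there are $g_k\in\Gamma$ with $g_ko\to\xi$ and $g_k^{-1}o\to\eta$. Normalize Busemann functions at $o$. The convex functions
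\begin{align*}
d_k(x)&=d(x,g_kx)-d(o,g_ko)\\
&=\bigl(d(x,g_kx)-d(o,g_kx)\bigr)+\bigl(d(x,g_k^{-1}o)-d(o,g_k^{-1}o)\bigr)
\end{align*}
converge locally uniformly to $b_\xi+b_\eta$, whose minimum set is $F$. Let $x_k$ minimize $d_k$ on the closed unit ball about $o$. After passing to a subsequence, $x_k\to x\in F$.

\textbf{Step 1.} \emph{After passing to a further subsequence, $x_k$ minimizes $d_k$ on $X$.}

This follows from convexity if $d(x,o)<1$, so assume that $d(x,o)=1$. Replacing each $g_k$ by its inverse and exchanging $\xi$ and $\eta$ if necessary, we have $\angle_x(o,\xi)\le\pi/2$. Let $C\subset\partial F$ be the chamber containing $\xi$. By the choice of $\xi$, the map $\tau|_C$ is isometric on a neighborhood of $\xi$. Choose $\zeta$ in this neighborhood with $\angle_x(o,\zeta)<\pi/2$.

Extend $[x_k,g_kx_k]$ to a line $c_k$. Then $\xi_k=c_k^+$ converges to $\xi$. Choose isometries $j_k$ from $C$ onto chambers containing $\xi_k$. A subsequence converges uniformly to an isometry onto a chamber $C'$ containing $\xi$; here we use the continuity of $\angle_y$ for each fixed $y$. Since $C'$ is rigid, (A3) gives $C'\subset\partial P(c)=\partial F$. By Proposition \ref{polytope}, $C'=C$. So we may arrange that $j_k\to\id_C$. Then $\zeta_k=j_k(\zeta)\to\zeta$ and $j_k^{-1}(\xi_k)\to\xi$. For large $k$, rigidity gives
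\[\angle_{x_k}(g_kx_k,\zeta_k)=\angle(\xi_k,\zeta_k)=d\bigl(\tau(\xi_k),\tau(\zeta_k)\bigr).\]

The line $g_k^{-1}c_k$ passes through $g_k^{-1}x_k$ and then through $x_k$, and its forward endpoint has type $\tau(\xi_k)$. So \eqref{type} gives
\[\angle_{x_k}(g_k^{-1}x_k,\zeta_k)\le\pi-\angle_{x_k}(g_kx_k,\zeta_k).\]
Fix a large $k$, let $m$ be the midpoint of $[x_k,g_kx_k]$, and put $y_t=\psi^{\zeta_k}_t(x_k)$. We have $d(y_t,g_ky_t)\le d(y_t,m)+d(y_t,g_k^{-1}m)$. By (A2) and the angle inequality above, it follows that
\[d_k(y_t)\le d_k(x_k)+o(t).\]
By (A1), $\angle_{x_k}(o,\zeta_k)<\pi/2$. Hence $d(o,y_t)\le1-at$ for some $a>0$ and all small $t$.

Suppose that $d_k(y)<d_k(x_k)$ for some $y\in X$. Moving from $y_t$ a distance $at$ toward $y$, we stay in the unit ball. By convexity, we lower $d_k$ by at least a fixed positive multiple of $t$. For small $t$, this contradicts the choice of $x_k$.

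\textbf{Step 2.} For large $k$, the isometry $g_k$ therefore has an axis $a_k$ with $a_k(0)=x_k$. These axes converge to the line through $x$ parallel to $c$. Let $C_k$ be a chamber containing $a_k^+$. Since $\tau(a_k^+)\to\tau(\xi)$, the point $a_k^+$ corresponds to an interior point of $\Delta$ for large $k$.

Write $P(a_k)=\R\times Y$. By rigidity and (A3), $C_k\subset\partial P(a_k)$. The points of $C_k$ at a small distance $\epsilon$ from $a_k^+$ determine a round $(n-2)$-sphere in $\partial Y$. Let $e,e'$ be antipodal points of this sphere. Rigidity of $C_k$ gives, for every $y\in Y$,
\[\cos2\epsilon=\cos^2\epsilon+\sin^2\epsilon\,\cos\angle_y(e,e').\]
Thus $\angle_y(e,e')=\pi$ for all $y$, and the sphere lies in the boundary of the Euclidean factor of $Y$. So $P(a_k)=\R^n\times Y_k$, where $a_k$ is tangent to the first factor.

If infinitely many $Y_k$ were unbounded, then the lines $a_k$ would lie in the boundaries of flat $(n+1)$-dimensional half-spaces. A limit of these would lie in $P(c)=F$, which is impossible. Fix a large $k$ such that $Y_k$ is bounded. Let $F_k=\R^n\times\{y_k\}$, where $y_k$ is the circumcenter of $Y_k$. Every isometry preserving $P(a_k)$ preserves $F_k$. A flat half-space bounded by $F_k$ would lie in $P(a_k)$, so there is none.

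The chambers $C_k$ and $g_kC_k$ lie in $\partial F_k$, and $a_k^+$ is interior to both. By Proposition \ref{polytope}, they are equal. Since $G$ is finite, some positive power $g$ of $g_k$ fixes $C_k$ pointwise. So $g$ acts on $F_k$ as a translation, and $F_k\subset\operatorname{Min}(g)$. The centralizer of $g$ in $\Gamma$ acts cocompactly on $\operatorname{Min}(g)$ \cite[Theorem 3.2]{Ruane}. It preserves $P(a_k)$, and hence $F_k$. Therefore $F_k$ is periodic.
\end{proof}

We use the following theorem of Stadler.

\begin{thm}[{\cite[Main Theorem]{St2}}]\label{Stadler}
Let $Z$ be a locally compact CAT(0) space with a geometric group action, in which every geodesic lies in an $n$-flat, where $n\ge2$. Suppose that $Z$ contains a periodic $n$-flat which bounds no flat $(n+1)$-dimensional half-space. Then $Z$ is a Riemannian symmetric space, a Euclidean building, or a nontrivial metric product.
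\end{thm}

\begin{thm}\label{rank rigidity}
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$. Then exactly one of the following holds: $\Gamma$ contains a rank one isometry; $X$ is an irreducible Riemannian symmetric space of rank at least two; or $X$ is a nontrivial metric product.
\end{thm}

\begin{proof}
In the last two cases every line lies in a flat plane, so the three cases exclude one another. Suppose that $X$ is not a nontrivial product.

If $n=1$, then $c_0$ bounds no flat half-plane. Its endpoints are dual by Theorem \ref{duality}. Hence $\Gamma$ contains a rank one isometry, by \cite[Lemmas III.3.1 and III.3.2]{Ba95}.

If $n\ge2$, then $X\ne\R$, so $X$ has no Euclidean factor. By Proposition \ref{closing} and Theorem \ref{Stadler}, $X$ is a symmetric space or a Euclidean building. An apartment in a building which is a homology manifold is closed, and it is open by invariance of domain. So such a building is flat, which has been excluded. Thus $X$ is an irreducible symmetric space of rank at least $n$.
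\end{proof}

\begin{cor}\label{cones}
For a CAT(0) manifold $X$ with a geometric action, the following are equivalent.
\begin{enumerate}[(i)]
\item Some asymptotic cone of $X$ has no cut-point.
\item No asymptotic cone of $X$ has a cut-point.
\item The Tits diameter of $X$ is finite.
\item The Tits diameter of $X$ is $\pi$.
\item $X$ is a nontrivial product or a symmetric space of rank at least two.
\end{enumerate}
\end{cor}

\begin{proof}
If (v) fails, then there is a rank one isometry. In that case the Tits diameter is infinite, and every asymptotic cone has cut-points \cite{KKL,KR}. If (v) holds, then the Tits boundary is a spherical join or a spherical building, so it has diameter $\pi$. Moreover, every segment of $X$ lies in a flat plane. The same is then true in each asymptotic cone, so no cone has a cut-point.
\end{proof}

\begin{cor}\label{decomposition}
Let $\Gamma$ act geometrically on a CAT(0) manifold $X$. Then
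\[X=\R^k\times Z\times Y_1\times\dots\times Y_m\qquad(k,m\geq0),\]
where $Z$ is a point or a symmetric space of noncompact type, and each $Y_i$ is a CAT(0) manifold whose isometry group is discrete and contains a rank one isometry. The group $\Gamma$ is virtually abelian or contains a nonabelian free group.
\end{cor}

\begin{proof}
Suppose that $\Isom(X)$ fixes a point $\xi\in\partial X$. Apply Theorem \ref{duality}(i) with $M=\{\xi\}$. By (A3), $\xi$ is an endpoint of a factor $\R$, and the reflection of that factor moves it. So there is no such point.

By Caprace and Monod \cite[Theorems 1.1 and 1.2]{CM}, there is an equivariant splitting $X=\R^k\times Z\times Y$, with $Z$ as in the statement, such that the pointwise stabilizer in $\Isom(Y)$ of every bounded set is open. Direct factors of homology manifolds are homology manifolds \cite[Theorem 1]{Raymond}. Let $K$ be the pointwise stabilizer of a ball in $Y$. It is compact and open, and it acts on every larger concentric ball through a finite group. A finite group acting on a connected homology manifold and fixing a nonempty open set acts trivially \cite{Smith}. So $K$ is trivial, and $\Isom(Y)$ is discrete.

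By \cite[Theorem 1.9]{CM}, $Y$ is a product of irreducible factors $Y_i$, which its isometries permute. Each group $\Isom(Y_i)$ is discrete and cocompact. In particular, $Y_i$ is not a symmetric space, and Theorem \ref{rank rigidity} provides a rank one isometry.

If $m=0$, then $X$ is a Riemannian symmetric space, and the last assertion is classical. If $m\ge1$, a finite index subgroup of $\Gamma$ maps onto a finite index subgroup of $\Isom(Y_1)$. This subgroup satisfies the duality condition and contains a rank one isometry. As $Y_1\ne\R$, it contains a nonabelian free group \cite[Theorem III.3.5]{Ba95}, which lifts to $\Gamma$.
\end{proof}

\section{Questions}\label{questions}

Proposition \ref{continuous} holds in every proper, geodesically complete CAT(0) space. In contrast, the exclusion of jumps depends on Lemma \ref{connected}.

\begin{exa}
Let $\Sigma$ be the incidence graph of a finite affine plane, with edges of length $\pi/3$. This graph is CAT(1). Let $A\subset\Sigma$ be the set of vertices which represent points. Then $\Ant(A)$ is the set of vertices which represent lines, and \eqref{exact} holds with $A$ in place of $A_z$. But parallel lines are at distance $4\pi/3$, so $\Ant(\Ant(A))\not\subset A$.
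\end{exa}

Thus, when geodesics branch in disconnected families, jumps cannot be excluded by the local argument of Proposition \ref{all steady}.

\begin{quest}
Does every geometric action on a proper, geodesically complete CAT(0) space satisfy the duality condition?
\end{quest}

The Riemannian theorem also holds for quotients of finite volume. We used compactness of the quotient at several points, including the appeal to Theorem \ref{Stadler}.

\begin{quest}
Does Theorem \ref{A} hold for properly discontinuous actions on CAT(0) manifolds whose quotient has finite Hausdorff measure?
\end{quest}

\end{document}
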